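\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{ThmABC}{Theorem}
\renewcommand{\theThmABC}{\Alph{ThmABC}}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\newtheorem{Example}[equation]{Example}

\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\GGG}{\mathcal G}
\newcommand{\DD}{\mathbb D}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Fg}{\mathfrak g}
\newcommand{\Fm}{\mathfrak m}
\newcommand{\Fn}{\mathfrak n}
\newcommand{\perf}{^{\mathrm{perf}}}
\newcommand{\red}{_{\mathrm{red}}}
\newcommand{\der}{^{\mathrm{der}}}
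\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\BC}{BC}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}

\begin{document}

\title[Perfect formal groups and perfectoid balls]{Non-commutative perfect formal groups and perfectoid balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that formal group laws with fractional exponents over a perfect field are nilpotent-by-reductive, and we classify the uniquely $p$-divisible group structures on perfectoid open balls by Lie algebras on the Fargues--Fontaine curve.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $k$ be a perfect field of characteristic $p$. Formal Lie groups over $k$, commutative or not, have a classical structure theory \cite{Dieudonne}. Perfectoid geometry leads to formal group laws whose exponents lie in $\ZZ[1/p]$. Universal covers of $p$-divisible formal groups are commutative examples, and the identity components of their automorphism groups give non-commutative examples \cite[\S4]{CS}. The problem of describing all such groups, and all group structures on the corresponding perfectoid balls, is an analogue of Hilbert's fifth problem: the tangent space is zero, so there is no adjoint representation to begin with.

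In this article we prove a structure theorem for all such groups over $k$, and we classify the uniquely $p$-divisible ones over an algebraically closed perfectoid field. The problem has been raised for commutative groups in \cite{Kedlaya, Dogan}. Our subject is the non-commutative case, where the answer is different, and where we know of no earlier general result.

The main results are Theorems \ref{Th:A}, \ref{Th:B}, and \ref{Th:C}. We first fix the terminology.

\subsection{Perfect formal groups}

Let $A_n=k[[x_1^{1/p^\infty},\ldots,x_n^{1/p^\infty}]]$ be the $(x_1,\ldots,x_n)$-adic completion of the perfect polynomial ring. A \emph{perfect formal group} of dimension $n$ is a group object in formal $k$-schemes whose underlying formal scheme is isomorphic to $\Spf A_n$. The group law of a formal Lie group $H$ also defines a perfect formal group $H\perf$, the limit of $H$ along the Frobenius.

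Not all perfect formal groups arise in this way. For instance,
\begin{equation}
\label{Eq:Heis}
(x,z)\cdot(x',z')=\Big(x+x',\;z+z'+\sum_{i\ge1}x^{p^{-i}}x'^{\,p^i}\Big)
\end{equation}
is not isomorphic to an ordinary group law; see Example \ref{Ex:Heis}.

A closed subgroup of a perfect formal group is called \emph{reduced} if it is again a perfect formal group. The quotient by a reduced normal subgroup is a perfect formal group; see \S\ref{Se:reduced}.

\subsection{Structure theorems}

For an algebraic group $R$ let $\hat R$ be the formal completion at the identity and $R\der$ the derived group.

\begin{ThmABC}
\label{Th:A}
Let $G$ be a perfect formal group of dimension $n$ over $k$.
\begin{enumerate}
\item
There is a largest nilpotent reduced normal subgroup $N$ of $G$. There are a connected reductive group $R\subseteq\GL_n$ over $k$ and a formal Lie group $H$ with
\[
\widehat{R\der}\subseteq H\subseteq\hat R,\qquad G/N\cong H\perf.
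\]
\item
There is a finite filtration of $G$ by reduced normal subgroups such that each successive quotient is the perfection of a power of\/ $\hat\GG_a$, of a $p$-divisible formal group, or of the formal completion of a semisimple group.
\end{enumerate}
\end{ThmABC}

Without torsion, only the second type of quotient occurs, and we obtain a Lie theory. For a nilpotent Lie algebra $\Fg$ over $\QQ$, or a functor of such, let $\exp\Fg$ denote $\Fg$ with the Baker--Campbell--Hausdorff product.

\begin{ThmABC}
\label{Th:B}
Let $\OO$ be the valuation ring of a completed algebraic closure of $k((t))$. For a perfect formal group $G$ over $k$ the following are equivalent.
\begin{enumerate}
\item The group $G(\OO)$ has no element of order $p$.
\item The $p$-th power map $P\colon G\to G$ is an isomorphism of formal schemes.
\item There is a finite central series of reduced subgroups of $G$ whose successive quotients are perfections of $p$-divisible formal groups.
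\item We have $G\cong\exp\Fg$, where $\Fg$ is the perfection of a $p$-divisible formal group, equipped with a nilpotent Lie bracket.
\end{enumerate}
\end{ThmABC}

Theorems \ref{Th:A} and \ref{Th:B} are proved in \S\ref{Se:normal-concl}.

\subsection{Perfectoid balls}

Let $C$ be an algebraically closed perfectoid field of characteristic $0$ or $p$. The perfectoid open ball $\DD^n$ is the generic fiber of $\Spf\OO_C[[x_1^{1/p^\infty},\ldots,x_n^{1/p^\infty}]]$. A group object in perfectoid spaces over $C$ whose underlying space is isomorphic to some $\DD^n$ will be called a \emph{ball group}. It is \emph{uniquely $p$-divisible} if its $p$-th power map is an isomorphism of perfectoid spaces.

Let $X$ be the Fargues--Fontaine curve of $C^\flat$ and $\QQ_p$. A vector bundle $\EE$ on $X$ has a Banach--Colmez space $\BC(\EE)$ of global sections, which is a commutative ball group if the slopes of $\EE$ lie in $(0,1]$. By a \emph{Lie algebra on $X$} we mean a vector bundle with an $\OO_X$-bilinear Lie bracket. If its slopes are positive, it is nilpotent.

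\begin{ThmABC}
\label{Th:C}
The functor $\Fn\mapsto\exp\BC(\Fn)$ is an equivalence from the category of Lie algebras on $X$ with slopes in $(0,1]$ to the category of uniquely $p$-divisible ball groups over $C$. In particular, every uniquely $p$-divisible ball group is nilpotent.
\end{ThmABC}

Theorem \ref{Th:C} is proved in \S\ref{Se:ball-concl}. Some hypothesis is needed for nilpotence, since the formal completion of $\SL_2$ also gives a ball group. We do not classify ball groups that are not uniquely $p$-divisible.

\subsection{Outline}

Each of the three theorems is used to prove the next.

\begin{enumerate}
\item
A perfect formal group behaves like a totally disconnected locally compact group on which the Frobenius acts as a contraction. The role of compact open subgroups is played by certain affine group schemes, called lattices. The group is the perfection of a formal Lie group iff it has a normal lattice. See \S\ref{Se:lattices}.
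\item
A minimal reduced normal subgroup $M$ of $G$ has a lattice $L$ which is normal in $G$. Then $G$ acts on the Lie algebra of $M/L$. These representations replace the adjoint representation, and their common kernel gives $N$. See \S\ref{Se:normal}.
\item
Let $G$ be a uniquely $p$-divisible ball group. Theorem \ref{Th:B}, applied to the reduction of $G$, shows that in suitable coordinates all large closed balls are subgroups in which commutators are $p^2$-th powers. See \S\ref{Se:large}.
\item
It follows that $g+h=\lim_m(g^{p^m}h^{p^m})^{1/p^m}$ exists and makes $G$ into a commutative ball group. This group is a Banach--Colmez space. See \S\ref{Se:powerful} and \S\S\ref{Se:commutative}--\ref{Se:additive}.
\item
Thus $G(C)$ acts by conjugation on a vector bundle on $X$. The action is unipotent, so $G$ is nilpotent, and the Mal'cev correspondence applies. See \S\ref{Se:ball-concl}.
\end{enumerate}

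\subsection{Relation with earlier work}

Kedlaya \cite{Kedlaya} determined the automorphisms of $A_1$ in answer to a question of Weinstein, and asked whether one-dimensional commutative perfect formal group laws are ordinary. Motivated by questions of Le Bras \cite{LeBras}, Do\u gan \cite{Dogan} showed that a formal $\QQ_p$-vector space on $\Spf A_1$ is the universal cover of a $p$-divisible group, with a conditional result in higher dimension. The commutative statements that we need are proved in Corollary \ref{Co:ordinary} and Proposition \ref{Pr:commutative}.

Non-commutative examples have been studied in connection with Igusa varieties and Hecke orbits by Caraiani--Scholze \cite{CS}, Chai--Oort (see \cite{Chai}), and D'Addezio--van Hoften \cite{DvH}, and as automorphism groups of bundles on $X$ by Fargues--Scholze \cite[\S III.5]{FS}. In these works a filtration or a Lie algebra is part of the construction. Theorem \ref{Th:B} shows that the Mal'cev completions of Tate unipotent groups considered in \cite{Chai} account for all torsion-free perfect formal groups.

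Several of our arguments adapt methods of group theory. Lattices are constructed by the stabiliser argument for van Dantzig's theorem. Theorem \ref{Th:A} is parallel to the results of Gl\"ockner--Willis \cite{GW10,GW21} on contraction groups; see also \cite{Beaumont}. In particular, Lemma \ref{Le:key} is modelled on \cite[\S4]{GW10}, with normal closures in place of cores. Lemma \ref{Le:reductive} is a case of the theorem of Chevalley and Dieudonn\'e on algebraic hulls; cf.\ \cite[Chap.~IV]{Dieudonne}. The limit formula for the addition and the calculations of \S\ref{Se:powerful} come from the work of Lazard \cite{Lazard} and Lubotzky--Mann \cite{LM}, as presented in \cite[Chap.~2 and 4]{DDMS}. We include proofs because our groups are not topologically finitely generated.

\subsection{Notation}

Formal schemes are viewed as functors on algebras, and quotients are fpqc quotients. Formal Lie groups are finite-dimensional and not necessarily commutative, but $p$-divisible formal groups are commutative. The $p$-th power map of any group is denoted by $P$.

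The Mal'cev correspondence \cite[Chap.~10]{Khukhro} says that $\exp$ is an isomorphism from the category of Lie algebras over $\QQ$ of nilpotency class at most $c$ to the category of uniquely divisible groups of class at most $c$. It is the identity on underlying sets and maps, and therefore applies to functors.

\section{Lattices}
\label{Se:lattices}

In this section we characterise perfect formal groups without coordinates and collect the basic facts on subgroups and quotients.

\subsection{Local group schemes}

Recall that a monomorphism of affine group schemes over $k$ is a closed immersion, and that quotients by closed normal subgroups are affine group schemes \cite[III, \S3, no.~7]{DG}.

An affine group scheme $W$ over $k$ will be called \emph{local} if every element of its augmentation ideal is nilpotent. Equivalently, $W$ is a limit of finite infinitesimal quotients. A closed subgroup $V\subseteq W$ is called \emph{open} if its ideal is finitely generated, that is, if $V$ is the inverse image of a subgroup of a finite quotient of $W$. In that case $W/V$ is a finite scheme. Its length $[W:V]$ is multiplicative in towers.

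\begin{Defn}
A group functor $G$ over $k$ is \emph{locally compact} if it is a union of local affine group schemes $W_0\subseteq W_1\subseteq\cdots$, each of which is open in the next. A subgroup of $G$ is closed (resp.\ open) if its intersection with each $W_i$ is closed (resp.\ open) in $W_i$. A \emph{lattice} is an open subgroup which is affine.
\end{Defn}

These notions do not depend on the $W_i$, because a morphism from an affine scheme to $G$ factors through some $W_i$.

Let $\Phi$ be the absolute Frobenius of the ind-scheme $G$, and assume that it is an isomorphism. Then $\Phi$ is a semilinear automorphism of the group $G$. Hence it permutes the closed subgroups and preserves normality, openness, and indices. We have $\Phi K\subseteq K$ for every closed subgroup $K$. If $V$ is an open subgroup of a lattice $W$, then $\Phi^mW\subseteq V$ for large $m$, because the generators of the ideal of $V$ are nilpotent. Consequently, for every lattice $W$,
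\begin{equation}
\label{Eq:contract}
\bigcap_{m\ge0}\Phi^mW=1,\qquad\bigcup_{m\ge0}\Phi^{-m}W=G.
\end{equation}

\subsection{Existence of lattices}

\begin{Prop}
\label{Pr:lattice}
A group functor $G$ is a perfect formal group iff it is locally compact and $\Phi$ is an isomorphism. In this case, for every lattice $W$ we have $G/W\cong\Spf k[[y_1,\ldots,y_n]]$, the formal scheme $G$ is the perfection of $G/W$, and $[W:\Phi W]=p^n$.
\end{Prop}

\begin{proof}
Let $G=\Spf A_n$ be a perfect formal group. Then $\Phi$ is an isomorphism. Let $U=\Spec A_n/(x_1,\ldots,x_n)$, and define a subgroup $W$ of $G$ by
\[
W(S)=\{g\in G(S)\mid U_S\,g=U_S\}.
\]
Since $1\in U$ we have $W\subseteq U$. The functions $(u,g)\mapsto x_i(ug^{\pm1})$ on $U\times U$ are elements of $\OO(U)\otimes_k\OO(U)$. Expand them with respect to a $k$-basis of the first factor. Only finitely many non-zero coefficients occur, and $W$ is their zero scheme in $U$. The coefficients vanish at $1$, so they are nilpotent. Thus $W$ is defined by a finitely generated ideal of definition $J$ of $A_n$. The subgroups $\Phi^{-m}W$ are defined by the Frobenius powers $J^{[p^m]}$, which shows that $G$ is locally compact.

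Conversely, let $G$ be locally compact with $\Phi$ invertible, and let $W$ be a lattice. By \eqref{Eq:contract}, $Y=G/W$ is the union of the finite local schemes $Y_m=\Phi^{-m}W/W$, and $Y_m$ is the fiber of $\Phi^m\colon Y\to Y$ over the base point. In particular all $Y_m$ with $m\ge1$ have the same tangent space. Hence $B=\lim\OO(Y_m)$ is a complete noetherian local ring with residue field $k$, and $\OO(Y_m)=B/\Fm_B^{[p^m]}$. The Frobenius $Y_{m+1}\to Y_m$ is flat because it is isomorphic to the projection
\[
\Phi^{-m-1}W/W\to\Phi^{-m-1}W/\Phi^{-1}W.
\]
By the local criterion of flatness, the Frobenius of $B$ is flat. So $B$ is regular by Kunz's theorem \cite{Kunz}, say $B=k[[y_1,\ldots,y_n]]$, and $Y_1$ has length $p^n$. Every lattice $W'\supseteq W$ is the limit of the schemes $W'/\Phi^jW$, so $G=\lim_jG/\Phi^jW$. The isomorphisms $\Phi^{-j}$ identify this limit with the limit of $Y$ along the Frobenius. Thus $G\cong\Spf A_n$.
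\end{proof}

\begin{Remark}
The dimension $n$ is well-defined, since it is the least number of generators of an ideal of definition of $A_n$. Indeed, by Nakayama's lemma such generators can be replaced by polynomials in the $x_i^{1/p^m}$ for some $m$, and then Krull's height theorem applies.
\end{Remark}

\begin{Cor}
\label{Co:ordinary}
A perfect formal group $G$ is the perfection of a formal Lie group iff it has a normal lattice. If $G$ is commutative with $p$ invertible and $T$ is a lattice, then $G/T$ is a $p$-divisible formal group, and $G=\bigcup_a p^{-a}T$.
\end{Cor}

\begin{proof}
If $W$ is a normal lattice, then $G/W$ is a formal Lie group with perfection $G$. Conversely, the kernel of $H\perf\to H$ is a normal lattice. In the second situation $p^{-1}T$ is a lattice, so $(G/T)[p]=p^{-1}T/T$ is finite. For each lattice $T'\supseteq T$ the infinitesimal group $T'/T$ is killed by a power of $p$.
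\end{proof}

If $H$ is a $p$-divisible formal group, every non-zero integer acts invertibly on $H\perf$, because an isogeny divides a power of the Frobenius. Thus $H\perf$ is the universal cover $T_pH[1/p]$ of $H$.

\begin{Example}
\label{Ex:Heis}
The series $\beta(x,x')=\sum_{i\ge1}x^{p^{-i}}x'^{\,p^i}$ is biadditive, so \eqref{Eq:Heis} is a group law. Suppose that it has a normal lattice $W$. For some power $q$ of $p$ we have $\{x^{1/q}=z^{1/q}=0\}\subseteq W\subseteq\{z^q=0\}$. Taking commutators shows that $(\beta(x,x')-\beta(x',x))^q$ is divisible by $x^{1/q}$. But this series contains the monomials $x^{q/p^i}x'^{\,qp^i}$ for all $i\ge1$.
\end{Example}

\subsection{Reduced subgroups}
\label{Se:reduced}

Let $G$ be a perfect formal group and $K$ a closed subgroup. By Proposition \ref{Pr:lattice}, $K$ is reduced iff $\Phi K=K$. The largest reduced subgroup of $K$ is
\[
K\red=\bigcap_{m\ge0}\Phi^mK,
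\]
and it is normal in $G$ if $K$ is. Intersections of reduced subgroups and kernels of homomorphisms of perfect formal groups are reduced.

If $K$ is reduced and normal, then $G/K=\bigcup_iW_i/(K\cap W_i)$ is locally compact with invertible Frobenius, hence a perfect formal group. The formula $[W:\Phi W]=p^{\dim G}$ gives
\[
\dim G=\dim K+\dim G/K.
\]
In particular, strict chains of reduced normal subgroups have length at most $\dim G$.

\begin{Lemma}
\label{Le:bounded}
A closed subgroup $K$ with $K\red=1$ is affine.
\end{Lemma}

\begin{proof}
Let $W$ be a lattice. The closed subgroups $\Phi^mK\cap W$ decrease and have trivial intersection. Since the ideal of $\Phi W$ in $W$ is finitely generated, there is an $m_0$ such that $\Phi^mK\cap W\subseteq\Phi W$ for all $m>m_0$. Thus $K\cap\Phi^{-m}W\subseteq\Phi^{1-m}W$ for $m>m_0$, and \eqref{Eq:contract} gives $K\subseteq\Phi^{-m_0}W$.
\end{proof}

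\begin{Cor}
\label{Co:images}
\begin{enumerate}
\item
For a homomorphism $f\colon G\to G'$ of perfect formal groups, $G/\ker f$ is a reduced subgroup of $G'$.
\item
For a homomorphism $\rho\colon G\to\GL_d$, the image $\rho(G)=G/\ker\rho$ is a formal Lie subgroup of\/ $\widehat{\GL}_d$ with perfection $G/(\ker\rho)\red$.
\end{enumerate}
\end{Cor}

\begin{proof}
(1) We can assume that $f$ is injective. For a lattice $W'$ of $G'$ we have $f^{-1}(W')\red=1$ by \eqref{Eq:contract}. So $f^{-1}(W')$ is affine, and $f^{-1}(W')\to W'$ is a closed immersion.

(2) The kernel of $\rho$ is open since it is defined by finitely many equations. By Lemma \ref{Le:bounded}, its image in $G/(\ker\rho)\red$ is a normal lattice. Finally, a monomorphism of formal Lie groups is a closed immersion.
\end{proof}

\subsection{Points}
\label{Se:points}

Let $C$ be a completed algebraic closure of $k((t))$, with valuation ring $\OO$ and maximal ideal $\Fm$. For a closed subgroup $K$ of $G$ let $K(\OO)=\lim_mK(\OO/t^m)$. Then $G(\OO)=\Fm^n$ in coordinates. We have $K(\OO)=K\red(\OO)$ since $\OO$ is reduced, and $H\perf(\OO)=H(\OO)$ for a formal Lie group $H$ since $\OO$ is perfect.

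On a closed perfectoid ball, the Gauss norm of a function is its supremum on $C$-points. Hence a series in $\OO[[x_1^{1/p^\infty},\ldots,x_n^{1/p^\infty}]]$ which vanishes on $\Fm^n$ is zero. It follows that commutativity and nilpotence of $G$ can be tested on $G(\OO)$.

Let $K$ be a reduced normal subgroup. Its centraliser $Z_G(K)$ is closed, by an expansion in a basis as in the proof of Proposition \ref{Pr:lattice}. It is normal, and it is reduced because $\Phi Z_G(K)=Z_G(\Phi K)$. By the preceding paragraph, $Z_G(K)(\OO)$ is the centraliser of $K(\OO)$ in $G(\OO)$.

\section{Normal subgroups}
\label{Se:normal}

This section contains the proofs of Theorems \ref{Th:A} and \ref{Th:B}. Throughout, $G$ is a perfect formal group over $k$. A \emph{minimal normal subgroup} is a minimal element among the non-trivial reduced normal subgroups.

\subsection{Invariant lattices}

\begin{Lemma}
\label{Le:key}
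Every reduced normal subgroup $M\ne1$ of $G$ has an open subgroup $U\ne M$ which is normal in $G$.
\end{Lemma}

\begin{proof}
Let $W$ be a lattice of $G$ and $L=W\cap M$. For $m\ge0$ let $V_m$ be the normal closure of $\Phi^mL$ in $W$, that is, the smallest closed normal subgroup of $W$ containing it. Then $L=V_0\supseteq V_1\supseteq\cdots$. Each open normal subgroup of $W$ contains $\Phi^mL$ for large $m$, so $\bigcap_mV_m=1$.

The group $\Phi V_m$ is the normal closure of $\Phi^{m+1}L$ in $\Phi W$. Thus
\[
\Phi^{m+1}L\subseteq\Phi V_m\subseteq V_{m+1},
\]
and $V_{m+1}$ is the normal closure of $\Phi V_m$ in $W$. If $V_m=V_{m+1}$ for some $m$, the sequence is therefore constant from $m$ on. Then $V_m=1$, so $L=1$ and $M=1$, which is excluded. We conclude that
\begin{equation}
\label{Eq:strict}
\Phi^mL\not\subseteq V_{m+1}\qquad\text{for all }m\ge0.
\end{equation}

The groups $U_m=\Phi^{-m}V_m$ form an increasing sequence of lattices of $M$ containing $L$, and $U_m$ is normalised by $\Phi^{-m}W$. So their union $U$ is normal in $G$. For fixed $j$, the sequence $U_m\cap\Phi^{-j}L$ is eventually constant because $[\Phi^{-j}L:L]$ is finite. Hence $U$ is an open subgroup of $M$. By \eqref{Eq:strict} it does not contain $\Phi^{-1}L$.
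\end{proof}

\begin{Prop}
\label{Pr:invariant}
A minimal normal subgroup $M$ of $G$ has a lattice which is normal in $G$.
\end{Prop}

\begin{proof}
For $U$ as in Lemma \ref{Le:key} we have $U\red=1$ by minimality. Now use Lemma \ref{Le:bounded}.
\end{proof}

\subsection{Centralisers of minimal normal subgroups}

Let $M$ be a minimal normal subgroup and $L$ a lattice of $M$ which is normal in $G$. Then $M_0=M/L$ is a formal Lie group with perfection $M$, and $G$ acts on $M_0$ by conjugation.

\begin{Lemma}
\label{Le:fixed}
Let $K$ be a reduced normal subgroup of $G$. If $K(\OO)$ centralises a non-trivial element of $M(\OO)$, then $K$ centralises $M$. This is the case when $K$ is nilpotent.
\end{Lemma}

\begin{proof}
By \S\ref{Se:points}, $M\cap Z_G(K)$ is a non-trivial reduced normal subgroup, so it equals $M$. If $K$ is nilpotent, the iterated commutator groups of $M(\OO)$ with $K(\OO)$ become trivial, and the last non-trivial one is centralised by $K(\OO)$.
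\end{proof}

\begin{Lemma}
\label{Le:comm-min}
If $M$ is commutative, then either $M_0\cong\hat\GG_a^d$, or $M_0$ is $p$-divisible and $M$ is central in $G$.
\end{Lemma}

\begin{proof}
The kernel $M[p]$ is a reduced normal subgroup of $G$, so it is $M$ or $1$. In the first case $M_0$ is a commutative formal Lie group killed by $p$, hence isomorphic to $\hat\GG_a^d$. In the second case $p\colon M\to M$ is an isomorphism, by Corollary \ref{Co:images} and a comparison of dimensions. Then $M_0$ is $p$-divisible by Corollary \ref{Co:ordinary}.

In that case let $\bar k\subseteq\OO$ be the algebraic closure of $k$. An element $g\in G(\OO)$ acts on $M_0$ by power series over $\OO$, which reduce to the identity modulo $\Fm$ since $G(\OO/\Fm)=1$. By the Dieudonn\'e--Manin classification, $M_0$ has the same endomorphisms over $\bar k$ and over $C$. So these series have coefficients in $\bar k$, and $g$ acts trivially. Thus $M$ is central.
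\end{proof}

\begin{Prop}
\label{Pr:centraliser}
Let $\sigma$ be the semisimplification of the representation of $G$ on $\Lie M_0$. Then $Z_G(M)=(\ker\sigma)\red$.
\end{Prop}

\begin{proof}
Let $K=(\ker\sigma)\red$. The inclusion $Z_G(M)\subseteq K$ is clear, and we have to show that $K$ centralises $M$.

Let $I$ be the augmentation ideal of $M_0$ and $\rho_j$ the representation of $G$ on $I/I^{j+1}$. The reduced normal subgroups $(\ker\rho_j)\red$ decrease, so they are constant for large $j$, and their eventual value acts trivially on $M_0$. Hence the image $\Gamma$ of $K(\OO)$ in $\Aut(M_{0,\OO})$ is isomorphic to $\rho_j(K(\OO))$ for large $j$. The elements of $K(\OO)$ act unipotently on $I/I^2$ and thus on $I/I^{j+1}$. By Kolchin's theorem, $\Gamma$ is nilpotent and killed by a power of $p$.

If $K\cap M=1$, then $K$ centralises $M$. Otherwise $M\subseteq K$. Then $M(\OO)$ modulo its centre is a subquotient of $\Gamma$, so $M$ is nilpotent, and $M$ is commutative by Lemma \ref{Le:fixed}. By Lemma \ref{Le:comm-min} we can assume that $M_0=\hat\GG_a^d$.

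In this case $\Gamma\subseteq\GL_d(D)$, where $D=C((\tau))$ is the skew field with $\tau a=a^p\tau$. The group $\Gamma$ is a locally finite $p$-group. A finite $p$-group has a non-zero fixed vector in every non-zero representation in characteristic $p$. Choosing a finite subgroup whose fixed space has least dimension, we see that $\Gamma$ has a non-zero fixed vector in every non-zero representation of finite dimension over $D$. Hence $\Gamma$ is unitriangular in some basis of $D^d$, and
\[
(g_1-1)\cdots(g_d-1)=0\qquad\text{for }g_1,\ldots,g_d\in\Gamma.
\]
This relation holds in $\End(M_{0,\OO})$, so $\Gamma$ fixes a non-zero element of $M_0(\OO)=M(\OO)$. Lemma \ref{Le:fixed} finishes the proof.
\end{proof}

\subsection{Formal subgroups of reductive groups}

Let $H$ be a formal Lie subgroup of $\widehat{\GL}_d$. The smallest closed subscheme $R$ of $\GL_d$ containing $H$ is a subgroup, called the Zariski closure of $H$. Its formation commutes with extensions of $k$. It is smooth and connected because $\OO(R)$ is a subring of the domain $\OO(H)$.

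\begin{Lemma}
\label{Le:reductive}
If $R$ is reductive, then $\widehat{R\der}\subseteq H$.
\end{Lemma}

\begin{proof}
We can assume that $k$ is algebraically closed. Let $R_m$ be the $m$-th Frobenius kernel of $R$ and $H_m=H\cap R_m$. The normaliser of $H_m$ in $R$ is closed and contains $H$, so it is $R$. Thus $R$ normalises $H$, and commutators of $H$ and $R_m$ lie in $H_m$. The kernel of the action of $R$ on $R_m/H_m$ therefore contains $H$, so it is $R$ as well. We obtain $gug^{-1}u^{-1}\in H$ for all $g\in R(k)$ and all points $u$ of $\hat R$.

Let $T$ be a maximal torus and $\alpha$ a root, with root group $U_\alpha$. Taking $g\in T(k)$ with $\alpha(g)\ne1$ gives $\hat U_\alpha\subseteq H$. Taking for $g$ a representative of the reflection in $\alpha$ gives $\alpha^\vee(\alpha(u))\in H$ for all points $u$ of $\hat T$. The product of the homomorphisms $\alpha^\vee\circ\alpha$ is a faithfully flat homomorphism from a power of $T$ to a maximal torus $T'$ of $R\der$. Hence $\hat T'\subseteq H$, and the big cell of $R\der$ gives the result.
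\end{proof}

\subsection{Conclusions}
\label{Se:normal-concl}

\begin{proof}[Proof of Theorem \ref{Th:A}]
Choose a maximal strict chain $1=G_0\subset\cdots\subset G_s=G$ of reduced normal subgroups. Then $M_i=G_i/G_{i-1}$ is a minimal normal subgroup of $G/G_{i-1}$. Let $\sigma_i$ be the associated representation of Proposition \ref{Pr:centraliser}, viewed as a representation of $G$. Put
\[
\rho=\sigma_1\oplus\cdots\oplus\sigma_s\colon G\to\GL_n,\qquad N=(\ker\rho)\red.
\]
By Proposition \ref{Pr:centraliser}, $N$ is the subgroup of $G$ acting trivially on all $M_i$. Thus $[N,G_i]\subseteq G_{i-1}$, and $N$ is nilpotent. If $K$ is any nilpotent reduced normal subgroup, its image in $G/G_{i-1}$ centralises $M_i$ by Corollary \ref{Co:images} and Lemma \ref{Le:fixed}. So $K\subseteq N$.

By Corollary \ref{Co:images}, $H=\rho(G)$ is a formal Lie group with perfection $G/N$. Its Zariski closure $R$ has the same invariant subspaces in $k^n$ as $G$. So $R$ has a faithful semisimple representation, and $R$ is reductive since $k$ is perfect. Lemma \ref{Le:reductive} completes the proof of (1).

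For (2), we apply (1) to the groups $G/G_{i-1}$, so it suffices to describe a minimal normal subgroup $M$ of $G$. If $M$ is commutative, this is done in Lemma \ref{Le:comm-min}. Otherwise $M\cap N=1$, because $N$ centralises $M$. Hence $M=\rho(M)\perf$. The Zariski closure $R'$ of $\rho(M)$ is normalised by $H$, thus by $R$. So $R'$ is reductive and not commutative. Its derived group $R''$ is a non-trivial semisimple normal subgroup of $R$, and $\widehat{R''}\subseteq\rho(M)$ by Lemma \ref{Le:reductive}. The reduced normal subgroup $(M\cap\rho^{-1}(R''))\red$ of $G$ has non-trivial $\OO$-points, so it equals $M$. Thus $\rho(M)=\widehat{R''}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:B}]
Let $M$ be a central reduced subgroup of $G$ which is the perfection of a $p$-divisible formal group, and let $m\ge1$. Since $m$ is invertible on $M$, the square formed by the $m$-th power maps of $G$ and $G/M$ and the projections $G\to G/M$ is Cartesian: it is a morphism of torsors which is equivariant for an automorphism of $M$.

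(1) $\Rightarrow$ (3). Assume that $G\ne1$ and let $M$ be a minimal normal subgroup. The group $\hat\GG_a^d$ and the completion of a non-trivial semisimple group have $\OO$-points of order $p$. By the proof of Theorem \ref{Th:A}(2) and Lemma \ref{Le:comm-min}, $M$ is therefore central and the perfection of a $p$-divisible formal group. The Cartesian square for $m=p$ shows that $G/M$ satisfies (1), and we conclude by induction on the dimension.

(3) $\Rightarrow$ (4). By the Cartesian squares and induction, all power maps of $G$ with $m\ge1$ are isomorphisms. The Mal'cev correspondence gives $G=\exp\Fg$. The additive group of $\Fg$ is a commutative perfect formal group on which $p$ is invertible, so Corollary \ref{Co:ordinary} applies.

The implications (4) $\Rightarrow$ (2) $\Rightarrow$ (1) are clear.
\end{proof}

The following consequence is the input for Theorem \ref{Th:C}.

\begin{Cor}
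\label{Co:powerful}
If $P\colon G\to G$ is an isomorphism, there are coordinates $G\cong\Spf A_n$ such that $W=\Spec A_n/(x_1,\ldots,x_n)$ is a subgroup whose commutator map factors through $P^2(W)$.
\end{Cor}

\begin{proof}
Write $G=\exp\Fg$ and choose a lattice $T$ of the additive group $\Fg$. It is a $\ZZ_{(p)}$-module, being a limit of finite commutative group schemes of $p$-power order. Since $T\times T$ is affine, the Lie bracket maps it into $p^{-a}T$ for some $a$. For $W=p^bT$, the bracket maps $W\times W$ into $p^{b-a}W$. Only finitely many terms of the Baker--Campbell--Hausdorff series occur, so for large $b$ we have $gh\in g+h+p^2W$ for all points $g,h$ of $W$. As $g^{-1}=-g$, it follows that $W$ is a subgroup of $G$ whose commutators lie in $p^2W=P^2(W)$. Any coordinates of the formal Lie group $\Fg/W$ have the required property.
\end{proof}

\section{Powerful groups}
\label{Se:powerful}

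This section concerns abstract groups. It provides the estimates needed to construct the addition in \S\ref{Se:additive}. For a subgroup $A$ we denote by $A^p$ the subgroup generated by its $p$-th powers.

\subsection{Nilpotent groups of finite exponent}

\begin{Lemma}
\label{Le:powerful}
Let $Q$ be a nilpotent group killed by $p^e$. Define $Q_0=Q$ and $Q_{a+1}=Q_a^p$, and assume that $[Q,Q]\subseteq Q_2$. Then $[Q_a,Q_b]\subseteq Q_{a+b+2}$, and $Q_a$ is the set of $p^a$-th powers in $Q$.
\end{Lemma}

\begin{proof}
For normal subgroups $A,B$ of $Q$ we have
\begin{equation}
\label{Eq:comm}
[A^p,B]\subseteq[A,B]^p\,[[A,B],Q].
\end{equation}
Indeed, modulo the last factor, $[A,B]$ is central and the commutator map on $A\times B$ is bimultiplicative. Next, a normal subgroup $D$ with $D=D^p[D,Q]$ is trivial. For $D/[D,Q]$ is abelian, $p$-divisible, and killed by $p^e$, so $D=[D,Q]$, and $Q$ is nilpotent. The same holds in every quotient of $Q$.

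We show that $[Q_a,Q]\subseteq Q_{a+2}$ by induction on $a$. Assume this for $a$ and let $D=[Q_{a+1},Q]$. Two applications of \eqref{Eq:comm} give
\[
D\subseteq Q_{a+3}\,[Q_{a+2},Q]\subseteq Q_{a+3}\,D^p\,[D,Q].
\]
So the image of $D$ in $Q/Q_{a+3}$ is trivial, as desired. The inclusion $[Q_a,Q_b]\subseteq Q_{a+b+2}$ now follows from \eqref{Eq:comm} by a second induction on $a$.

Since $Q_b$ is central modulo $Q_{b+2}$, the map $P$ induces a surjective homomorphism $Q_b/Q_{b+1}\to Q_{b+1}/Q_{b+2}$. Hence $Q_e=Q_{e+1}$ and thus $Q_e=1$. Let $g\in Q_{a+1}$. Suppose that $g\equiv x^p$ modulo $Q_{b+1}$ with $x\in Q_a$ and $b\ge a$, which holds for $b=a$ with $x=1$. Then there is a $z\in Q_b$ with $g\equiv x^pz^p\equiv(xz)^p$ modulo $Q_{b+2}$. After finitely many steps we find that $g\in P(Q_a)$. Thus $Q_{a+1}=P(Q_a)$.
\end{proof}

\subsection{The limit formula}

Let $\Gamma$ be a group on which $P$ is bijective. For $m\ge0$ we obtain a new group law on $\Gamma$ by transport of structure,
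\[
s_m(g,h)=P^{-m}\big(P^m(g)P^m(h)\big).
\]

\begin{Prop}
\label{Pr:limit}
Let $U$ be a subgroup of $\Gamma$, and let $U_a=P^a(U)$ as a subset. Assume that all commutators of elements of $U$ lie in $U_2$. Assume also that there is a family of normal subgroups $N$ of $U$ such that each $U/N$ is nilpotent and killed by a power of $p$, and $U_a=\bigcap_NU_aN$ for all $a$. Then the $U_a$ are normal subgroups of $U$, and for $g,h\in U$ we have $s_m(g,h)\in U$ and
\[
s_{m+1}(g,h)\equiv s_m(g,h)\equiv s_m(h,g)\pmod{U_{m+1}}.
\]
\end{Prop}

\begin{proof}
Lemma \ref{Le:powerful}, applied to the groups $U/N$, shows that $U_aN$ is a normal subgroup, and that commutators of $U_a$ and $U_b$ lie in $U_{a+b+2}N$. So $U_a$ is a normal subgroup and $[U_a,U_b]\subseteq U_{a+b+2}$. In particular $s_m(g,h)\in U$.

We claim that for $x,y\in U$ and $b\ge0$,
\begin{equation}
\label{Eq:roots}
x^p\equiv y^p\pmod{U_{b+1}}\quad\Longrightarrow\quad x\equiv y\pmod{U_b}.
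\end{equation}
Write $y=xz$ and suppose that $z\in U_c$ with $c<b$. Then $y^p\equiv x^pz^p$ modulo $U_{c+2}$, so $z^p\in U_{c+2}$. Since $P$ is injective, $z\in U_{c+1}$. The claim follows by induction on $c$.

The elements $u=P^m(g)$ and $v=P^m(h)$ commute modulo $U_{2m+2}$. Hence $u^pv^p$, $(uv)^p$, and $(vu)^p$ are congruent modulo $U_{2m+2}$. They are the images under $P^{m+1}$ of $s_{m+1}(g,h)$, $s_m(g,h)$, and $s_m(h,g)$. Now apply \eqref{Eq:roots} $m+1$ times.
\end{proof}

\section{Groups on perfectoid balls}

In this section we prove Theorem \ref{Th:C}. By the tilting equivalence we can assume that $C$ has characteristic $p$. Changing notation, let $\OO$ be its valuation ring, $\Fm$ the maximal ideal, and $k$ the residue field. We fix a section $k\to\OO$. The letter $\varpi$ denotes a non-zero element of $\Fm$, so that $k$ is the filtered colimit of the rings $\OO/\varpi$.

\subsection{Banach--Colmez spaces}
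\label{Se:BC}

We will use the following known results.

\begin{itemize}
\item[(a)]
The curve $X$ is an integral scheme with $H^0(X,\OO_X)=\QQ_p$. Every vector bundle on $X$ is a direct sum of the stable bundles $\OO_X(\lambda)$, $\lambda\in\QQ$. Slopes add under tensor products, there is no non-zero map $\OO_X(\lambda)\to\OO_X(\mu)$ for $\lambda>\mu$, and bundles with positive slopes are generated by global sections. See \cite[Chap.~5 and 8]{FF}.
\item[(b)]
For a $p$-divisible formal group $H$ over $\bar\FF_p$, the generic fiber of $H\perf\times\Spf\OO$ is $\BC(\EE)$ for a bundle $\EE$ with slopes in $(0,1]$, and all such bundles occur. See \cite[\S15.2]{Berkeley} or \cite[\S II.2]{FS}.
\item[(c)]
The functor $\BC$ from bundles with positive slopes to sheaves of $\QQ_p$-vector spaces is fully faithful \cite{LeBras}. Note that homomorphisms between the ball groups in (b) are $\QQ_p$-linear by continuity.
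\item[(d)]
Every $p$-divisible group over $\OO/\varpi$ is isogenous to the base change of a $p$-divisible group over $\bar\FF_p$ \cite[Theorem 5.1.4]{SW}. Here we use that $\OO/\varpi=\OO_{C'}/p$ for the untilt $C'$ defined by $p-[\varpi]$.
\end{itemize}

By (a), a Lie algebra $\Fn$ on $X$ with positive slopes is nilpotent, since there is no non-zero map $\Fn^{\otimes c}\to\Fn$ for large $c$. Together with (b), this shows that the functor of Theorem \ref{Th:C} is well-defined.

\subsection{Large subgroups}
\label{Se:large}

Let $\OO[[x^{1/p^\infty}]]$ be the $(\varpi,x_1,\ldots,x_n)$-adic completion of the perfect polynomial ring over $\OO$. It consists of the series $\sum a_ix^i$ with $a_i\in\OO$ such that $a_i\to0$ on each bounded set of exponents. These are exactly the functions on $\DD^n$ which are bounded by $1$. Such a series is topologically nilpotent if its constant term vanishes. Hence a morphism of open balls which preserves the origin extends uniquely to the formal models. As in \S\ref{Se:points}, morphisms of balls are determined by their effect on $C$-points.

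Let $G$ be a uniquely $p$-divisible ball group. After a translation of the coordinates, the identity is the origin. Then $G$ is the generic fiber of a formal group $\GGG=\Spf\OO[[x^{1/p^\infty}]]$ on which $P$ is an isomorphism. Its reduction $\GGG_k$ is a perfect formal group. A change of coordinates of $\GGG_k$ lifts along $k\to\OO$, so we can and will assume that the coordinates reduce to those of Corollary \ref{Co:powerful}. For $r\in|C^\times|$ with $r<1$ let $B_r\subseteq G$ be the closed ball of radius $r$.

\begin{Lemma}
\label{Le:balls}
There is an $r_0<1$ such that for $r\ge r_0$ the ball $B_r$ is a subgroup of $G$, and its commutators lie in $P^2(B_r)$.
\end{Lemma}

\begin{proof}
Let $f(x,x')$ be a coordinate of one of the maps $gh$, $g^{-1}$, and $P^{-2}(ghg^{-1}h^{-1})$. By Corollary \ref{Co:powerful}, the reduction of $f$ over $k$ lies in the ideal generated by the variables $x_i,x_i'$. So the coefficients in $f$ of the monomials outside this ideal lie in $\Fm$. They tend to zero, hence they are all divisible by some $\varpi$. Then $|f|\le r$ on $B_r\times B_r$ for $r\ge|\varpi|$.
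\end{proof}

\begin{Lemma}
\label{Le:pronil}
Let $r\ge r_0$ and $U=B_r(C)$. For each $\varpi$ there is a normal subgroup $N$ of $U$ such that $U/N$ is nilpotent and killed by a power of $p$, and each coset of $N$ has diameter at most $|\varpi|$ in $C^n$. In particular, $P^m$ converges to the origin uniformly on $U$.
\end{Lemma}

\begin{proof}
Choose $t\in\Fm$ with $r<|t|$ and put $y_i=x_i/t$. Since $B_{|t|}$ is a group, $E=(\OO/\varpi)[y^{1/p^\infty}]$ is a Hopf algebra over $\OO/\varpi$. It is free as a module, and $U$ acts on it by right translation. Expand the elements $\Delta(y_i)\in E\otimes E$ with respect to the monomial basis of the second factor. Let $f_1,\ldots,f_s$ be the coefficients that occur, and let $M\subseteq E$ be their span. By the counit axiom we have $y_i\in M$, and by coassociativity $\Delta(f_l)=\sum_jf_j\otimes c_{jl}$ for some $c_{jl}\in E$. So $M$ is stable under $U$, and
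\[
uf_l-f_l=\sum_j\big(c_{jl}(u)-c_{jl}(1)\big)f_j\qquad\text{for }u\in U.
\]
The $c_{jl}$ involve only finitely many monomials, and $|y_i(u)|\le r/|t|<1$. Hence there is a $\pi\in\Fm$ with $(u-1)M\subseteq\pi M$ for all $u\in U$.

The endomorphisms of $M$ with image in $\pi M$ form a nilpotent ideal $J$ of the $\FF_p$-algebra $\End_\OO(M)$. The group $1+J$ is nilpotent and killed by a power of $p$. Let $N$ be the kernel of $U\to1+J$. For $u\in U$ and $v\in N$ we have $y_i(uv)\equiv y_i(u)$ modulo $\varpi$, which gives the bound on the diameter.
\end{proof}

\subsection{The commutative case}
\label{Se:commutative}

We use the description of $p$-divisible groups by Tate module schemes in the form of \cite[\S7.1]{HL}. A flat affine commutative group scheme $T$ over a ring is isomorphic to $T_pH$ for a $p$-divisible group $H$ provided that $p\colon T\to T$ is injective, $T/pT$ is finite locally free, and $T\to\lim_mT/p^mT$ is an isomorphism.

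\begin{Prop}
\label{Pr:commutative}
A commutative uniquely $p$-divisible ball group $G$ is isomorphic to $\BC(\EE)$ for a vector bundle $\EE$ with slopes in $(0,1]$.
\end{Prop}

\begin{proof}
For $S=\OO/\varpi$ consider the flat affine $S$-scheme
\[
T=\Spec S[x^{1/p^\infty}]/(x_1,\ldots,x_n)\subseteq\GGG_S.
\]
Its reduction $T_k$ is a lattice of $\GGG_k$, so $Q=T_k/pT_k$ is finite. As a scheme, $T$ is the base change of $T_k$, which gives a faithfully flat morphism of schemes $q\colon T\to Q_S$. If $|\varpi|$ is sufficiently close to $1$, then $T$ is a subgroup of $\GGG_S$, the morphism $q$ is a homomorphism, and its kernel is $pT$. Indeed, the first two conditions ask for the vanishing of finitely many functions. The third asks for the equality of two finitely generated ideals, since $pT$ is defined by the functions $x_i\circ P^{-1}$. All three hold over $k$, which is the colimit of the rings $S$. We fix such a $\varpi$.

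By Lemma \ref{Le:pronil}, the functions $x_i\circ P^m$ tend to zero in the Gauss norm of $B_r$, and therefore in the adic topology of $\OO[[x^{1/p^\infty}]]$. The same holds for $x_i^{1/p^j}\circ P^m$ with $j$ fixed. It follows that
\[
\GGG_S=\bigcup_mp^{-m}T,\qquad\bigcap_mp^mT=1.
\]
The quotients $T/p^mT$ are successive extensions of $Q_S$, hence finite locally free, and $T$ is faithfully flat over each of them. So $T\to\lim_mT/p^mT$ is faithfully flat with trivial kernel, thus an isomorphism. We obtain $T=T_pH$ for a $p$-divisible group $H$ over $S$, and $\GGG_S=T_pH[1/p]$.

By \S\ref{Se:BC}(d), $\GGG_S$ is the base change of $T_pH_1[1/p]$ for a $p$-divisible group $H_1$ over $\bar\FF_p$. This group is formal because $\GGG(k)=1$. Thus $\GGG$ and $H_1\perf\times\Spf\OO$ are isomorphic modulo $\varpi$. A perfect $\varpi$-adically complete ring is the limit along the Frobenius of its reduction modulo $\varpi$. So the isomorphism lifts to an isomorphism of formal groups over $\OO$, and \S\ref{Se:BC}(b) gives the result.
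\end{proof}

\subsection{The additive structure}
\label{Se:additive}

Let again $G$ be any uniquely $p$-divisible ball group.

\begin{Prop}
\label{Pr:additive}
The underlying space of $G$ has the structure of a commutative ball group $G^+$ with the following properties. Multiplication by $m\in\ZZ$ in $G^+$ is the $m$-th power map of $G$, and conjugation by any element of $G(C)$ is an automorphism of $G^+$.
\end{Prop}

\begin{proof}
Let $r\ge r_0$ and $U=B_r(C)$. Since $P$ is a homeomorphism of $G(C)$, the sets $U_a=P^a(U)$ are closed. Hence $U_a=\bigcap_NU_aN$ for the subgroups $N$ of Lemma \ref{Le:pronil}. In view of Lemma \ref{Le:balls}, Proposition \ref{Pr:limit} applies to $U\subseteq G(C)$. Each $N$ contains $U_m$ for large $m$. Therefore the coordinates of the morphisms $s_m\colon G\times G\to G$ form Cauchy sequences for the supremum norm on $U\times U$, which is the Gauss norm of $B_r\times B_r$. As $r\ge r_0$ is arbitrary, the $s_m$ converge to a morphism $s\colon G\times G\to G$. It maps $B_r\times B_r$ to $B_r$, and it is symmetric by Proposition \ref{Pr:limit}.

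Each $s_m$ is a group law on $U$ with the same identity, inverses, and powers as the original one. By uniform convergence and the continuity of $s$, the same holds for $s$. Conjugation commutes with each $s_m$, and hence with $s$. These identities hold on $C$-points, so they hold as identities of morphisms.
\end{proof}

\subsection{Conclusions}
\label{Se:ball-concl}

\begin{Prop}
\label{Pr:nilpotent}
The group $G$ is nilpotent, and its $m$-th power map is an isomorphism for all $m\ge1$.
\end{Prop}

\begin{proof}
By Propositions \ref{Pr:additive} and \ref{Pr:commutative} we have $G^+\cong\BC(\EE)$, which gives the second assertion. By \S\ref{Se:BC}(c), conjugation defines a homomorphism
\[
\Ad\colon G(C)\to\Aut(\EE),
\]
whose kernel is the centre of $G(C)$. Let $h$ be the rank of $\EE$, and let $F$ be the compositum of all extensions of $\QQ_p$ of degree at most $h$. This is a finite extension of $\QQ_p$. The characteristic polynomial of an automorphism of $\EE$ has coefficients in $H^0(X,\OO_X)=\QQ_p$, so its roots lie in $F^\times$. Since $G(C)$ is divisible, each eigenvalue of $\Ad(g)$ is an $m$-th power in $F^\times$ for every $m$, and is therefore equal to $1$. By Kolchin's theorem for the generic fiber of $\EE$, the image of $\Ad$ is nilpotent. So $G(C)$ is nilpotent, and hence so is $G$.
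\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:C}]
By the Mal'cev correspondence, homomorphisms $\exp\BC(\Fn)\to\exp\BC(\Fn')$ are the same as homomorphisms of Lie algebras $\BC(\Fn)\to\BC(\Fn')$. By \S\ref{Se:BC}(c), these are the maps of bundles $\Fn\to\Fn'$ which respect the bracket of global sections. Since $\Fn$ is globally generated, the functor is fully faithful.

Let $G$ be a uniquely $p$-divisible ball group. By Proposition \ref{Pr:nilpotent} and the Mal'cev correspondence, $G=\exp\Fg$ for a Lie algebra object $\Fg$ with the same underlying space. By Proposition \ref{Pr:commutative}, the additive group of $\Fg$ is $\BC(\Fn)$ for a bundle $\Fn$ with slopes in $(0,1]$. It remains to show that the bracket of $\Fg$ comes from a bracket of $\Fn$.

For each $v\in H^0(X,\Fn)=\Fg(C)$, the endomorphism $[v,-]$ of $\Fg$ comes from an endomorphism $\ad(v)$ of $\Fn$, by \S\ref{Se:BC}(c). Choose global sections $v_1,\ldots,v_s$ which define a surjection $\pi\colon\OO_X^s\to\Fn$, and let
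\[
\beta'\colon\OO_X^s\otimes\Fn\to\Fn
\]
be the map with components $\ad(v_i)$. For a global section $w$ of $\Fn$ we have
\[
\beta'(-\otimes w)=-\ad(w)\circ\pi,
\]
because both sides send the $i$-th basis vector to $[v_i,w]$. Since global sections generate $\Fn$, the map $\beta'$ vanishes on $\ker(\pi)\otimes\Fn$. So it induces $\beta\colon\Fn\otimes\Fn\to\Fn$, and $\beta(v\otimes w)=[v,w]$ for all global sections $v,w$. Antisymmetry and the Jacobi identity hold for $\beta$ because they hold on global sections. The bracket of $\BC(\Fn)$ defined by $\beta$ agrees with that of $\Fg$ on $C$-points, so the two are equal.
\end{proof}

\begin{Example}
For $h\ge2$ the bundle $\bigwedge^2\OO_X(1/h)$ is semistable of slope $2/h\le1$, so it has a non-zero map to $\OO_X(1)$. Any such map makes $\OO_X(1/h)\oplus\OO_X(1)$ into a Lie algebra of class two. This bundle has degree $2$, so we obtain non-commutative uniquely $p$-divisible group structures on $\DD^2$. By Theorem \ref{Th:C}, different values of $h$ give non-isomorphic groups.
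\end{Example}

\end{document}
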